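\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cstar}{\CC^\times}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\cO}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\title{Local Boundedness of Mori Contractions and Flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to Z$ be a contraction of a smooth $n$-fold with $-K_X$ relatively
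ample. When $Z$ is a point, a theorem of Koll\'ar, Miyaoka, and Mori says
that $X$ lies in a bounded family. We prove the relative version, with no
hypothesis on $Z$. The scheme-theoretic fibres lie in a bounded family
which depends only on $n$. The embedding dimensions, multiplicities, and
Cartier indices of $Z$ and of the flip, and the fibres of the flip, are
also bounded in terms of $n$. The same holds for klt pairs with bounded
denominators and with local volumes bounded below. The proof rests on a
volume estimate for the relative anticanonical cone.
\end{abstract}

\maketitle

\section{Introduction}

Ruan proposed that quantum cohomology should be followed through the steps
of the minimal model program \cite{Ruan}. Many results in this direction
start from an explicit local model for the birational map. Examples are the
work of Li and Ruan on threefold flops \cite{LR}, the proof by Coates,
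Corti, Iritani, and Tseng of the Crepant Resolution Conjecture for type $A$
surface singularities \cite{CCIT}, and Iritani's formula for blow-ups
\cite{Iritani}. This raises a basic question: how many local models are
there? For extremal contractions of smooth threefolds the answer is Mori's
short list \cite{Mori}. No list can be expected in general, but one can ask
whether its finiteness properties persist. In this note we show that they
do. In each dimension the fibres of all Mori contractions of smooth
varieties, whether small, divisorial, or of fibre type, form a bounded
family. The singularities which they create have bounded embedding
dimension, multiplicity, and index. It follows that the singularities
reached after $k$ steps of a minimal model program are bounded in terms of
$k$ and the dimension, independently of the smooth variety from which one
starts. The precise statement is Theorem~\ref{thm:main} below, which also
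covers orbifolds and pairs.

The proof uses the local volume of a klt singularity. In
Section~\ref{sec:cones} we attach to a contraction $X\to Z$ a single
singularity, the vertex of its relative anticanonical cone. In
Section~\ref{sec:volumes} we recall local volumes and state the theorem.
The main step is Proposition~\ref{pro:cone} in
Section~\ref{sec:degeneration}, which bounds the local volume of the cone
from below using only the local volumes of $X$. A theorem of Xu and Zhuang
\cite{XZ3} then gives equations of bounded degree for a degeneration of the
cone. We lift these equations and read off the fibres, the base, and the
flip. The proof of Theorem~\ref{thm:main} occupies the last part of
Section~\ref{sec:degeneration}.

Several special cases and related results are known. When $Z$ is a point,
Theorem~\ref{thm:main} is due to Koll\'ar--Miyaoka--Mori \cite{KMM} for
smooth $X$, and follows from Birkar's theorem \cite{Birkar:BAB} in general.
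For smooth fourfolds, Kawamata classified small contractions
\cite{Kawamata} and Andreatta--Wi\'sniewski studied two-dimensional fibres
\cite{AW}. Birkar proved boundedness of Fano type fibrations when the base
and the log canonical class are bounded \cite{Birkar:fibrations}, and
bounded the log discrepancies of the base from below \cite{Birkar:base}.
The preprint \cite{OpenAI} produces, for $\epsilon$-lc contractions, one
function on the base with log canonical threshold bounded below; under our
stronger hypothesis, Theorem~\ref{thm:main}(2) controls every function. The
closest work is that of Han, Qi, and Zhuang \cite{HQZ}, surveyed in
\cite{Qi}. They bound the singularities and fibres which occur in minimal
model programs starting from a \emph{fixed} pair of general type, with
bounds depending on that pair. The idea of applying \cite{XZ3} to the
relative cone, and of deducing boundedness of fibres from it, is theirs.
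What is new here is that no global input is needed.

\section{Fano Contractions and Their Cones}
\label{sec:cones}

We work over $\CC$ and use the terminology of \cite{KM}. A pair
$(X,\Delta)$ consists of a normal quasi-projective variety and an effective
$\QQ$-divisor with $K_X+\Delta$ $\QQ$-Cartier. We write $A_{X,\Delta}(w)$
for the log discrepancy of a real valuation $w$, and regard the centre of
$w$ as a closed subvariety. If $D$ is an effective $\QQ$-Cartier divisor
then $(X,\Delta+D)$ is lc at $x$ exactly when $w(D)\le A_{X,\Delta}(w)$ for
all $w$ whose centre contains $x$. A set of projective schemes is
\emph{bounded} if its members occur as fibres of one projective morphism
between schemes of finite type.

A \emph{Fano contraction} $f\colon(X,\Delta)\to Z$ is a projective morphism
with $f_*\cO_X=\cO_Z$ such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is
$f$-ample. We do not assume that $f$ is extremal. Fix a closed point
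$z\in Z$ and put $F=f^{-1}(z)$. We take $Z$ to be affine, and shrink it
around $z$ when convenient. A valuation of $\CC(X)$ \emph{lies over $z$} if
its centre on $X$ meets $F$. For non-zero $g\in\cO_{Z,z}$, let $\ord_z g$
be the largest $k$ with $g\in\fm_z^k$.

If $f$ is birational then $(X,\Delta)$ has a log canonical model
$f^+\colon(X^+,\Delta^+)\to Z$ \cite{BCHM}. The map
$X\dashrightarrow X^+$ extracts no divisors, $K_{X^+}+\Delta^+$ is
$f^+$-ample, and $A_{X^+,\Delta^+}\ge A_{X,\Delta}$. For a flipping
contraction $X^+$ is the flip, and for an extremal divisorial contraction
of a $\QQ$-factorial variety $X^+=Z$.

Choose $m\ge1$ such that $L=-m(K_X+\Delta)$ is Cartier, and set
\begin{align*}
R_j&=H^0(X,jL), & R&=\bigoplus_{j\ge0}R_j, & Y&=\Spec R.
\end{align*}
We call $Y$ the \emph{cone}. Its \emph{vertex} $o$ is the point with ideal
$\fm_z\oplus\bigoplus_{j>0}R_j$. Let $\pi\colon V\to X$ be the total space
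of $\cO_X(-L)$, with zero section $X_0$, and put
\[
\Delta_V=\pi^*\Delta+\left(1-\tfrac1m\right)X_0.
\]
The pair $(V,\Delta_V)$ is klt. Since $K_V+X_0\sim\pi^*K_X$ and
$X_0\sim-\pi^*L$, we have $K_V+\Delta_V\sim_\QQ0$. The natural map
$p\colon V\to Y$ is projective and birational, and $p^{-1}(o)$ is
set-theoretically the copy of $F$ in $X_0$. With $\Delta_Y=p_*\Delta_V$ we
therefore have
\begin{equation}
\label{eq:crepant}
K_V+\Delta_V=p^*(K_Y+\Delta_Y),
\end{equation}
and $(Y,\Delta_Y)$ is klt.

\begin{rem*}
If $X$ is smooth, $\Delta=0$, and $m=1$ then $V$ is the local Calabi--Yau
manifold $K_X$ and $p$ is a crepant resolution. For $\PP^1\to\{\mathrm{pt}\}$
it is the resolution of the $A_1$ surface singularity.
\end{rem*}

\section{Local Volumes}
\label{sec:volumes}

Let $x$ be a closed point of an $n$-dimensional klt pair $(X,\Delta)$. The
volume of a valuation $w$ with centre $x$, and the \emph{local volume} of
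$x$ \cite{Li}, are
\begin{align*}
\vol(w)&=\lim_{k\to\infty}\frac{n!}{k^n}\dim\cO_{X,x}/\{w\ge k\}, &
\hvol(x,X,\Delta)&=\inf_w A_{X,\Delta}(w)^n\vol(w).
\end{align*}
The infimum is over $w$ of finite log discrepancy. The local volume is at
most $n^n$ \cite[Theorem~1.6]{LX}. It equals $n^n$ at a smooth point when
$\Delta=0$, and equals $n^n/|G|$ at the origin of $\CC^n/G$ when $G$
contains no reflections. By \cite[Corollary~1.4]{XZ1}, every $\QQ$-Cartier
Weil divisor $D$ satisfies
\begin{equation}
\label{eq:index}
(\text{Cartier index of $D$ at $x$})\le n^n/\hvol(x,X,\Delta).
\end{equation}
We will obtain lower bounds for volumes from the following observation.

\begin{lem*}
Let $Z'\to Z$ be a birational morphism of $d$-dimensional varieties which
sends the closed point $z'$ to $z$, and let $w$ be a valuation with centre
$z'$. If $w(g)\le\lambda\ord_z g$ for all non-zero $g\in\cO_{Z,z}$, then
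the volume of $w$ on $Z'$ is at least $\lambda^{-d}$.
\end{lem*}

\begin{proof}
The space $\cO_{Z,z}/\{w\ge k\}$ injects into $\cO_{Z',z'}/\{w\ge k\}$ and
surjects onto $\cO_{Z,z}/\fm_z^{\lceil k/\lambda\rceil}$. The multiplicity
of $Z$ at $z$ is at least $1$.
\end{proof}

We can now state our result.

\begin{thm}
\label{thm:main}
Fix positive integers $n$, $N$ and a real number $v>0$. There is a constant
$C=C(n,N,v)$ with the following property. Let $f\colon(X,\Delta)\to Z$ be a
Fano contraction with $\dim X=n$ and $N\Delta$ integral, and let $z\in Z$
be a closed point such that
\[
\hvol(x,X,\Delta)\ge v\qquad\text{for every closed point $x\in f^{-1}(z)$.}
\]
\begin{enumerate}
\item For each $k\ge1$ the scheme $X\times_Z\Spec(\cO_{Z,z}/\fm_z^k)$ lies
in a bounded family which depends only on $n$, $N$, $v$, and $k$. In
particular the scheme-theoretic fibres are bounded.
\item The embedding dimension and the multiplicity of $Z$ at $z$ are at
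most $C$, and
\[
w(g)\le C\,A_{X,\Delta}(w)\,\ord_z g
\]
for all valuations $w$ lying over $z$ and all non-zero $g\in\fm_z$.
\item If $\dim Z>0$ then near $z$ there is a klt pair $(Z,\Delta_Z)$ with
$\hvol(z,Z,\Delta_Z)\ge1/C$. Every $\QQ$-Cartier Weil divisor on $Z$ has
Cartier index at most $C$ at $z$.
\item If $f$ is birational then $(X^+,\Delta^+)$ has local volume at least
$1/C$ at every closed point over $z$, and
\[
A_{X,\Delta}(w)\le A_{X^+,\Delta^+}(w)\le C\,A_{X,\Delta}(w)
\]
for all $w$ lying over $z$. Moreover \textup{(1)} holds with $X^+$ in place
of $X$.
\end{enumerate}
\end{thm}

\begin{cor*}
Let $X^0\dashrightarrow X^1\dashrightarrow\cdots\dashrightarrow X^k$ be
steps of a minimal model program, where $X^0$ is a smooth $n$-fold and
$k\ge0$. Then the embedding dimension, multiplicity, and Gorenstein index
of every point of $X^k$ are bounded in terms of $n$ and $k$. The fibres of
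all Fano contractions of $X^k$, and of their flips, lie in a bounded family
which depends only on $n$ and $k$.
\end{cor*}

\begin{proof}
Every point of $X^0$ has local volume $n^n$. By Theorem~\ref{thm:main}(4)
and induction, the local volumes of $X^k$ are bounded below in terms of $n$
and $k$. Now use \eqref{eq:index}, apply part (2) to the identity map of
$X^k$, and apply parts (1) and (4) to its contractions.
\end{proof}

In particular the fibres of Mori contractions of smooth $n$-folds have
finitely many homeomorphism types. So only finitely many cohomology rings
underlie the quantum cohomology of the local models.

\begin{rem*}
Ampleness cannot be weakened to nefness: the crepant resolution of the
$A_r$ surface singularity is smooth, and its fibre has $r$ components. Nor
can the bound on local volumes be weakened to a bound on log discrepancies:
for coprime $a$ and $b$ the blow-up of $\CC^3$ with weights $(1,a,b)$ is a
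terminal Fano contraction with reduced fibre $\PP(1,a,b)$.
\end{rem*}

\section{Stable Degeneration}
\label{sec:degeneration}

In this Section we first extract what we need from the theory of local
volumes. We then bound the local volume of the cone, convert that bound
into equations for $R$, and deduce Theorem~\ref{thm:main}.

\subsection{Singularities with Volume Bounded Below}

We use three results about an $n$-dimensional klt singularity
$x\in(X,\Delta)$.
\begin{itemize}
\item \emph{Stable degeneration} (see \cite{XZ1,XZ2}, and
\cite[Section~2]{XZ3} for the full history). There is a unique valuation
$u$ with $A_{X,\Delta}(u)=1$ which computes $\hvol(x,X,\Delta)$; we call it
the \emph{minimizer}. The domain $\gr_u\cO_{X,x}$ is finitely generated.
Its spectrum, with the induced boundary and the Reeb vector given by the
grading, is a K-semistable log Fano cone with the same local volume. The
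valuation defined by the grading has log discrepancy $1$.
\item \emph{Boundedness} \cite[Theorem~1.1]{XZ3}. K-semistable log Fano
cones of dimension $n$, with coefficients in a fixed finite set and local
volume at least $v$, are fibres of finitely many finite-type families of
klt singularities with fibrewise good torus actions. The Reeb vectors lie
in the Lie algebras of these tori.
\item \emph{The uniform Izumi inequality} \cite[Lemma~3.4]{Zhuang}, which
we need only for the minimizer. There is $c>0$ depending only on $n$ such
that, for every non-zero $g\in\fm_x$, the log canonical threshold of $g$ at
$x$ with respect to $(X,\Delta)$ is at least $c/u(g)$.
\end{itemize}
We refer to degrees in $\gr_u\cO_{X,x}$ as \emph{weights}.

\begin{pro}
\label{pro:bounded}
There is an integer $C=C(n,N,v)$ such that the following hold whenever
$N\Delta$ is integral, $\hvol(x,X,\Delta)\ge v$, and $u$ is the minimizer.
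\begin{enumerate}
\item A minimal set of homogeneous generators for $\gr_u\cO_{X,x}$ has at
most $C$ elements, and their weights lie in $[1/C,C]$. The ideal of
relations between them is generated in weights at most $C$.
\item $w(g)\le C\,A_{X,\Delta}(w)\,u(g)$ for all non-zero $g\in\fm_x$ and
all $w$ whose centre contains $x$.
\end{enumerate}
\end{pro}

\begin{proof}
Part (2) restates the uniform Izumi inequality. For (1), note that the
boundary of the degeneration has coefficients in $\frac1N\mathbb{Z}$, so
the boundedness theorem applies. After stratifying the bases, each of the
finitely many families embeds equivariantly in an affine space with a
linear torus action, with the vertex at the origin, and is cut out by
finitely many semi-invariant polynomials. So $\gr_u\cO_{X,x}$ has a
presentation with boundedly many non-zero homogeneous generators and with
homogeneous relations of bounded ordinary degree.

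Log canonical thresholds take finitely many values in a finite-type family,
so the thresholds of these generators are bounded below. The grading
valuation has log discrepancy $1$. Hence the weights of the generators, and
so also those of the relations, are bounded above. Eliminating a redundant
generator does not change the weights of the relations, and the weights of
minimal generators and minimal relations do not depend on any choices. This
gives the upper bounds.

Any generator belongs to a set of $n$ algebraically independent generators.
If these have weights $\rho_1,\dots,\rho_n$ then counting monomials gives
\[
(\rho_1\cdots\rho_n)^{-1}\le\vol(u)=\hvol(x,X,\Delta)\le n^n.
\]
As each $\rho_i$ is bounded above, each is bounded below.
\end{proof}

\subsection{From $X$ to the Cone}

From now on $f$ and $z$ are as in Theorem~\ref{thm:main}, and
$C_1,C_2,\ldots$ denote positive integers which depend only on $n$, $N$,
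and $v$.

We first fix $m$. By \eqref{eq:index}, after shrinking $Z$ the divisor
$N\lfloor n^n/v\rfloor!\,(K_X+\Delta)$ is Cartier. By Koll\'ar's effective
base point free theorem \cite{Kollar}, in its relative form \cite{Fujino},
there is $m_0=m_0(n,N,v)$ such that $H=-m_0(K_X+\Delta)$ is Cartier and
globally generated. Kawamata--Viehweg vanishing gives $H^i(X,jH)=0$ for
$i>0$ and $j\ge0$. By Castelnuovo--Mumford regularity the map
$H^0(jH)\otimes H^0(H)\to H^0((j+1)H)$ is onto for $j\ge n$, and so
$(n+1)H$ is very ample over $Z$. We take
\begin{align*}
m&=(n+1)m_0\ge2, & L&=-m(K_X+\Delta),
\end{align*}
and form the cone $(Y,\Delta_Y)$ as in Section~\ref{sec:cones}. As $Z$ is
affine, $R_1$ generates $1$-jets of $L$ at every closed point $x\in X$.
Taking products, we see that
\begin{equation}
\label{eq:jets}
R_j\longrightarrow\cO_X(jL)\otimes\cO_{X,x}/\fm_x^{j+1}
\qquad\text{is onto for all $j\ge1$.}
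\end{equation}
Let $C_1$ be the constant of Proposition~\ref{pro:bounded} for $(n,N,v)$.
The count of functions in the next proof is modelled on the familiar
inequality between local volumes and $\alpha$-invariants
\cite[Section~2]{XZ3}. The difference is that we count only those sections
which are detected by their jets at a single point.

\begin{pro}
\label{pro:cone}
$\hvol(o,Y,\Delta_Y)\ge v\,C_1^{-n}\,m^{-(n+1)}$.
\end{pro}

\begin{proof}
Let $u$ be the minimizer at $o$. By uniqueness it is invariant under the
action of $\Cstar$ on $Y$. The homogeneous components $s_j\in R_j$ of an
element $s\in R$ are linear combinations of translates of $s$, so
\begin{equation}
\label{eq:invariant}
u(s)=\min_j u(s_j).
\end{equation}
The centre of $u$ on $V$ lies in $p^{-1}(o)$. Choose a closed point of this
centre; it is a point $x\in F$ of the zero section. Trivialize $L$ near
$x$. This identifies $V$ locally with $X\times\CC$. If $t$ is the
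co-ordinate on $\CC$ then a section $s\in R_j$ becomes a function $g_st^j$
with $g_s\in\cO_{X,x}$.

Let $u_x$ be the minimizer for $x\in(X,\Delta)$. By
Proposition~\ref{pro:bounded}(1) we have $u_x(\fm_x)\ge1/C_1$, and so
$\fm_x^{j+1}\subset\{u_x>j/C_1\}$. By \eqref{eq:jets} there is therefore a
subspace $W_j\subset R_j$ which $s\mapsto g_s$ maps isomorphically onto
$\cO_{X,x}/\{u_x>j/C_1\}$. Since $\vol(u_x)\ge v$,
\begin{equation}
\label{eq:count}
\dim W_j\ge\bigl(v+o(1)\bigr)\frac{j^n}{C_1^n\,n!}
\qquad\text{as $j\to\infty$.}
\end{equation}

Let $s\in W_j$ be non-zero, with $j\ge1$. Then $u_x(g_s)\le j/C_1$, so
$(X,\Delta+\frac1j\dv g_s)$ is lc at $x$ by
Proposition~\ref{pro:bounded}(2). Now
\[
\Delta_V+\tfrac1{mj}\dv(g_st^j)
=\pi^*\Bigl(\Delta+\tfrac1{mj}\dv g_s\Bigr)+X_0,
\]
and this boundary is lc at $(x,0)$. The centre of $u$ contains that point,
and $A_{V,\Delta_V}(u)=1$ by \eqref{eq:crepant}. Hence $u(s)\le mj$.

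By \eqref{eq:invariant}, the space $\bigoplus_{1\le j<k/m}W_j$ therefore
injects into $\cO_{Y,o}/\{u\ge k\}$. Summing \eqref{eq:count} gives
$\vol(u)\ge v\,C_1^{-n}m^{-(n+1)}$, and $\vol(u)$ is the local volume
of~$o$.
\end{proof}

\subsection{From the Cone to Equations}

The divisor $mN\Delta_Y$ is integral. By Proposition~\ref{pro:cone} we can
thus apply Proposition~\ref{pro:bounded} to $o\in(Y,\Delta_Y)$. Let $C_2$
be the resulting constant, and let $u$ again be the minimizer at $o$. By
\eqref{eq:invariant} the ring
\[
G=\gr_u R=\bigoplus_{j\ge0}G_j,\qquad G_j=\gr_u R_j,
\]
is graded both by weight and by $j$, which we call the \emph{degree}.
Choose minimal generators of $G$ which are homogeneous for both gradings,
and lift them to homogeneous elements of $R$. Call those of degree zero
$\xi_1,\dots,\xi_a\in\fm_z$, and those of positive degree
$\eta_1,\dots,\eta_b$. Write $\hO$ for the completion of $\cO_{Z,z}$, and
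let
\[
P=\CC[\![\xi_1,\dots,\xi_a]\!][\eta_1,\dots,\eta_b],
\]
where the $\xi_i$ and $\eta_i$ now stand for variables with the same
degrees and weights. The weight of an element of $P$ is the least weight of
a monomial in it, and its initial form is the sum of the terms of that
weight.

\begin{pro}
\label{pro:equations}\
\begin{enumerate}
\item The natural map $P\to R\otimes_{R_0}\hO$ is onto, and each non-zero
homogeneous element $s$ has a homogeneous preimage of weight $u(s)$.
\item The kernel is generated by elements $\Phi_l$, homogeneous for the
degree and of weight at most $C_2$, whose initial forms generate the ideal
of relations of $G$.
\item We have $a+b\le C_2$. The $\eta_i$ and the $\Phi_l$ have degree at
most $C_2^2$.
\item $C_2^{-1}\ord_z g\le u(g)\le C_2\ord_z g$ for all non-zero $g\in\hO$.
\end{enumerate}
\end{pro}

\begin{proof}
As $u$ has finite log discrepancy, its valuation ideals define the
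$\fm_o$-adic topology on $R$, by the Izumi inequality of \cite{Li}. Since
$\fm_z^kR_j\subset\fm_o^k\cap R_j\subset\fm_z^{k-j}R_j$ for $k\ge j$, they
define the $\fm_z$-adic topology on $R_j$. So $R_j\otimes\hO$ is the
completion of $R_j$ with respect to $u$, and its associated graded is
$G_j$.

In each degree, $P\to R\otimes\hO$ is thus a filtered map between complete
filtered spaces with discrete sets of weights, and it is onto on associated
gradeds. Successive approximation gives (1). It follows from (1) that every
bihomogeneous relation of $G$ is the initial form of an element of the
kernel. Lift a minimal bihomogeneous set of relations in this way to
elements $\Phi_l$. A second successive approximation shows that they
generate the kernel, which proves (2).

The valuation $\ord_{X_0}$ has log discrepancy $1/m$, takes the value $j$
on non-zero elements of $R_j$, and has a centre on $Y$ which contains $o$.
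By Proposition~\ref{pro:bounded}(2) the degree of each $\eta_i$ is at most
$C_2$ times its weight. The same then holds for every monomial, and (3)
follows.

The first inequality in (4) holds because $u(\fm_z)\ge1/C_2$. If
$u(g)>C_2k$ then, by (1), $g$ is a power series in the $\xi_i$ all of whose
monomials have weight greater than $C_2k$. Each such monomial has more than
$k$ factors, so $\ord_z g>k$. This proves the second inequality.
\end{proof}

To control the flip we need a pluricanonical divisor with mild
singularities. This is supplied by a determinant of the equations which are
linear in the $\eta_i$.

\begin{pro}
\label{pro:canonical}
Suppose that $f$ is birational. After shrinking $Z$, there are a non-zero
function $g$ on $Z$ with $\ord_z g\le C_2^3$ and a divisor
$E\sim m(K_X+\Delta)$ with $0\le E\le f^*\dv g$.
\end{pro}

\begin{proof}
Let $\eta_1,\dots,\eta_r$ be the generators of degree $1$; we have $r\ge1$
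since $R_1\ne0$. The equations of degree $1$ have the form
\[
\Phi_l=\sum_{i=1}^r c_{li}(\xi)\,\eta_i.
\]
If $\Phi_l$ has weight $\rho_l$ then $u(c_{li})\ge\rho_l-u(\eta_i)$. Let
$\bar c_{li}\in G_0$ be the class of $c_{li}$ in weight
$\rho_l-u(\eta_i)$. By Proposition~\ref{pro:equations}(2), the matrix
$(\bar c_{li})$ presents $G_1$ as a module over the domain $G_0$.

As $f$ is birational, for each $i$ there are non-zero $h,h'\in R_0$ with
$h\eta_i=h'\eta_1$. Taking initial forms shows that the quotient of $G_1$
by the submodule generated by the class of $\eta_1$ is a torsion module. So
the matrix $(\bar c_{li})_{i\ge2}$ has a non-zero minor of size $r-1$; when
$r=1$ we take this minor to be $1$. Let $\hat g\in\hO$ be the corresponding
minor of $(c_{li})_{i\ge2}$. Its initial form is the minor just found, so
$u(\hat g)\le(r-1)C_2\le C_2^2$. Proposition~\ref{pro:equations}(4) gives
$\ord_z\hat g\le C_2^3$.

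By Cramer's rule $\hat g$ annihilates $(R_1/R_0\eta_1)\otimes\hO$.
Annihilators of finite modules commute with completion, so the annihilator
of $R_1/R_0\eta_1$ contains a non-zero element $g$ with
$\ord_z g\le C_2^3$. For each $s\in R_1$ we can write $gs=h\eta_1$ with
$h\in R_0$, and then $g/\eta_1=h/s$ is regular wherever $s$ does not
vanish. As $L$ is globally generated, $g/\eta_1$ is a regular section of
$\cO_X(-L)$. Let $E$ be its divisor.
\end{proof}

\subsection{The Proof of Theorem \ref{thm:main}}

(1) By Proposition~\ref{pro:equations} the $\xi_i$ generate the maximal
ideal of $\hO$, and
\[
X\times_Z\Spec(\cO_{Z,z}/\fm_z^k)=\Proj R/\fm_z^kR
=\Proj\CC[\xi,\eta]\big/\bigl((\xi_1,\dots,\xi_a)^k+(\Phi_l)_l\bigr).
\]
There are finitely many possibilities for $a$, $b$, and the degrees of the
$\eta_i$ and $\Phi_l$. Modulo $(\xi_1,\dots,\xi_a)^k$ the $\Phi_l$ lie in a
vector space of bounded dimension, so boundedly many of them suffice.
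Letting their coefficients vary gives finitely many projective families
over affine spaces, and these contain all the schemes in question.

(2) The embedding dimension of $Z$ at $z$ is at most $a\le C_2$. The ring
$G_0$ is a quotient of $\CC[\xi_1,\dots,\xi_a]$ by polynomials of ordinary
degree at most $C_2^2$, so by B\'ezout's theorem the variety
$\Spec G_0\subset\CC^a$ has bounded degree.
Proposition~\ref{pro:equations}(4) shows that this variety has dimension
$\dim Z$. It also shows that $\dim\cO_{Z,z}/\fm_z^{k+1}$ is at most the
dimension of the part of $G_0$ of weight at most $C_2k$. That part is
spanned by monomials of ordinary degree at most $C_2^2k$. Letting
$k\to\infty$ bounds the multiplicity.

Let $g\in\fm_z$ be non-zero and put $C_3=C_2^2$. By
Propositions~\ref{pro:bounded}(2) and~\ref{pro:equations}(4), the pair
$(Y,\Delta_Y)$ remains lc at $o$ when we add
$(C_3\ord_z g)^{-1}\dv g$ to the boundary. By \eqref{eq:crepant} the same
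is true of $(V,\Delta_V)$ along $p^{-1}(o)$. Since $V$ is locally
$X\times\CC$, it is true of $(X,\Delta)$ along $F$. Thus
\begin{equation}
\label{eq:izumi}
w(g)\le C_3\,A_{X,\Delta}(w)\,\ord_z g
\qquad\text{for all $w$ lying over $z$.}
\end{equation}

(3) Let $D$ be a general member of $|L|$ and put $B=\Delta+\frac1mD$. Then
$K_X+B\sim_\QQ0$. By Bertini's theorem $(X,\Delta+D)$ is lc, and $m\ge2$,
so
\begin{align}
\label{eq:bertini}
w(D)&\le A_{X,\Delta}(w), & A_{X,B}(w)&\ge\tfrac12A_{X,\Delta}(w).
\end{align}
The canonical bundle formula \cite{Ambro} gives a projective resolution
$\sigma\colon Z'\to Z$ and $\QQ$-divisors $B'$, $M'$ on $Z'$ such that
$K_{Z'}+B'+M'\sim_\QQ0$, $M'$ is nef over $Z$, and $\sigma_*B'\ge0$.
Moreover, for every prime divisor $Q$ over $Z$, the number
$t_Q=A_{Z',B'}(Q)$ is the log canonical threshold of the pull-back of $Q$,
with respect to the crepant pull-back of $(X,B)$, over the generic point of
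$Q$. In particular $(Z',B')$ is sub-klt. If the centre of $Q$ contains $z$
then \eqref{eq:izumi} and \eqref{eq:bertini} give
\[
\ord_Q g\le2C_3\,t_Q\,\ord_z g.
\]

As $\sigma$ is birational, $M'$ is nef and big over the affine variety $Z$.
So $M'\sim_\QQ\Gamma$ for some $\Gamma\ge0$ with $(Z',B'+2\Gamma)$ sub-klt.
Put $\Delta_Z=\sigma_*(B'+\Gamma)$. Then
$\sigma^*(K_Z+\Delta_Z)=K_{Z'}+B'+\Gamma$, and so
$A_{Z,\Delta_Z}(Q)\ge t_Q/2$. Hence $(Z,\Delta_Z)$ is klt, and it remains
lc at $z$ when we add $(4C_3\ord_z g)^{-1}\dv g$. The Lemma in
Section~\ref{sec:volumes} gives
$\hvol(z,Z,\Delta_Z)\ge(4C_3)^{-\dim Z}$. The bound on Cartier indices
follows from \eqref{eq:index}.

(4) Write $A=A_{X,\Delta}$ and $A^+=A_{X^+,\Delta^+}$, and consider only
valuations $w$ of finite log discrepancy which lie over $z$. If the centre
of $w$ on $X^+$ is a closed point then, by \eqref{eq:izumi} and the Lemma,
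its volume on $X^+$ satisfies
\begin{equation}
\label{eq:volplus}
\vol(w)\ge\bigl(C_3\,A(w)\bigr)^{-n}.
\end{equation}
Since $A^+\ge A$, the local volumes of $(X^+,\Delta^+)$ over $z$ are at
least $C_3^{-n}$.

Let $E$ be as in Proposition~\ref{pro:canonical}. By \eqref{eq:izumi} we
have $w(E)\le C_4A(w)$, where $C_4=C_3C_2^3$. Let $E^+$ and $D^+$ be the
push-forwards of $E$ and $D$ to $X^+$. The divisors $m(K_X+\Delta)-E$ and
$m(K_X+\Delta)+D$ are principal, so each has the same pull-back to a common
resolution as its push-forward does. It follows that
\[
m\bigl(A^+(w)-A(w)\bigr)=w(E)-w(E^+)=w(D^+)-w(D).
\]
The first equality gives $m(A^+-A)\le C_4A$, which is the upper bound
for $A^+$. Together with \eqref{eq:bertini}, the second then gives
$w(D^+)\le(1+C_4)A(w)$.

Finally put $\kappa=1/(4+4C_4)$ and
$\Delta'=\Delta^++\bigl(\frac1m+\kappa\bigr)D^+$. Then
\[
A_{X^+,\Delta'}(w)=A_{X,B}(w)-\kappa\,w(D^+)\ge\tfrac14A(w).
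\]
So $(X^+,\Delta')$ is klt after shrinking $Z$, and by \eqref{eq:volplus}
its local volumes over $z$ are at least $(4C_3)^{-n}$. The coefficients of
$\Delta'$ have bounded denominators, and
\[
-(K_{X^+}+\Delta')\sim_\QQ-\kappa D^+\sim_\QQ\kappa m\,(K_{X^+}+\Delta^+)
\]
is ample over $Z$. Thus $(X^+,\Delta')\to Z$ is a Fano contraction to which
part (1) applies, with constants that depend only on $n$, $N$, and $v$.
Theorem~\ref{thm:main} is proved. \hfill$\Box$

\begin{rem*}
The theorem applies to a crepant resolution $X\to Z$ once we are given an
effective divisor $S$ with $-S$ relatively ample and an integer $e\ge1$
with $(X,\frac1eS)$ lc. Indeed we can take $\Delta=\frac1{2e}S$ and
$v=(n/2)^n$. The bounds then depend on $e$, and the type $A$ surface
singularities show that they must. We do not know whether $e$ can be bounded
in terms of the dimension and the second Betti number of the fibre. In
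particular we do not prove that flops of smooth $n$-folds are bounded.
\end{rem*}

\begin{rem*}
The constants in Theorem~\ref{thm:main} are not explicit, because those in
\cite{XZ3} are not. The lower bound on local volumes also gets worse at
each step, so the Corollary says nothing about termination of flips.
\end{rem*}

\end{document}
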